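\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Quot}{\operatorname{Quot}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Hilbert schemes for four-dimensional regular algebras]{Hilbert schemes and moduli of sheaves for four-dimensional regular algebras}
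\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Artin and Zhang's conjecture on the projectivity of Hilbert schemes for every noetherian Artin--Schelter regular algebra $A$ of global dimension four that is generated in degree one. We prove more when $A$ has Hilbert series $(1-t)^{-4}$, as the four-dimensional Sklyanin algebras do. In that case the Hilbert polynomial of every cyclic module is that of a subscheme of the ordinary $\PP^3$, Gotzmann's regularity theorem holds with its classical bound, and semistable torsion-free sheaves have projective moduli spaces. The proofs use no classification, no defining relations, and no normal elements. The classical induction on hyperplane sections is replaced by Bogomolov's inequality, which we prove for all these algebras.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper $\Bbbk$ is an algebraically closed field of arbitrary characteristic, and $A$ is a connected graded $\Bbbk$-algebra such that
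\begin{equation}\label{eq.standing}
\begin{gathered}
\text{$A$ is a left and right noetherian Artin--Schelter regular domain}\\
\text{whose global dimension and Gelfand--Kirillov dimension are four.}
\end{gathered}
\end{equation}
Every noetherian Artin--Schelter regular algebra of global dimension four that is generated in degree one satisfies \eqref{eq.standing}; see \cite[Thm.~3.9]{ATV} and \cite[Cor.~1.5]{LPWZ}. We call $A$ a \emph{quantum $\PP^3$} if, in addition, its Hilbert series is $(1-t)^{-4}$.

The best known examples are the four-dimensional Sklyanin algebras \cite{SmithStafford,TateVdB}. Smith \cite{Smith} derives many of their properties from a geometric object, an elliptic quartic together with four points. That object parametrizes the point modules of a general Sklyanin algebra, and the secant lines to the quartic parametrize its line modules \cite{LS}. Shelton--Vancliff \cite{SV} study the corresponding schemes for other quantum $\PP^3$'s. Points and lines, however, account for only two Hilbert polynomials. One would like to know whether all the curves, surfaces, and vector bundles on such a space are parametrized by projective schemes.

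Artin--Zhang \cite{AZ} construct the relevant Hilbert functors. For strongly noetherian algebras satisfying their strong $\chi$ condition, they show that the functor of quotients with a given Hilbert polynomial is an algebraic space, locally of finite type, that is a countable union of projective schemes \cite[Thm.~E5.1]{AZ}. They conjecture that it is a projective scheme \cite[Conj.~E5.2]{AZ}. Chan \cite{Chan} proves the conjecture for quantum planes. Moduli of sheaves on quantum planes are constructed by Nevins--Stafford \cite{NS} and De Naeghel--Van den Bergh \cite{DV}, and Rains \cite{Rains} treats noncommutative rationally ruled surfaces.

What is missing in higher dimensions is a bound on regularity. The classical bounds \cite{Mumford,Gotzmann} come from restricting to a hyperplane, but $A/Ax$ is usually not a ring. Nor can one argue case by case, since the four-dimensional regular algebras have not been classified; see \cite{Ingalls} for the present state of that problem.

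We will prove the following for every $A$ satisfying \eqref{eq.standing}.
\begin{enumerate}
\item Every slope-semistable torsion-free module satisfies Bogomolov's inequality $\ch_1^2\geq2\ch_0\ch_2$ (Theorem~\ref{thm.Bogomolov}).
\item For every finitely generated graded module $F$ and every Hilbert polynomial $\chi$, the functor $\Quot(F,\chi)$ is a projective scheme (Theorem~\ref{thm.Quot}). Thus the Artin--Zhang conjecture is true for $A$.
\end{enumerate}
When $A$ is a quantum $\PP^3$ we also prove the following.
\begin{enumerate}
\setcounter{enumi}{2}
\item If $I\ne0$ is a graded left ideal and $A/I$ has no socle, then the Hilbert polynomial of $A/I$ has Gotzmann's form
\begin{equation}\label{eq.Gotzmann.form}
 \sum_{i=1}^s\binom{m+a_i-i+1}{a_i},\qquad 2\geq a_1\geq\dots\geq a_s\geq0,
\end{equation}
and $I$ is $s$-regular (Theorem~\ref{thm.Gotzmann}).
\item The Gieseker-semistable torsion-free sheaves with a given Hilbert polynomial have a projective moduli space (Theorem~\ref{thm.moduli}).
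\end{enumerate}
All our bounds depend on $A$ only through its Hilbert series. The bound in (3) is best possible, since it is attained for the polynomial ring.

Section~3 proves (1). The difference between the two sides of Bogomolov's inequality can be measured by a number that is superadditive on short exact sequences and is zero on free modules. In dimension four, two extensions turn any reflexive module into a free one, and the inequality follows. This step is special to dimension four. Section~4 deduces (2).

Section~5 proves an inequality for first differences of Hilbert functions that does the work of a hyperplane section, and deduces (3). Section~6 uses the same inequality to prove (4). Appendix~A translates our notation into the language of sheaves. Appendix~B shows that the Cohen--Macaulay property, which is often part of the definition of a quantum $\PP^3$, need not be assumed.

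\subsection{Acknowledgment of borrowed ideas}

The extensions in Theorem~\ref{thm.Bogomolov} are those in Horrocks's construction of monads \cite{Horrocks,BH}. Deducing a vanishing theorem from Bogomolov's inequality is an idea of Mumford's, developed by Reider \cite{Reider}. The truncated resolutions in \S5 were suggested by Eisenbud--Schreyer \cite{ES}, and the way we cut a module at a fixed slope by the tilting construction in \cite{BMT}. The strict decrease argument in \S5.2 is modelled on \cite[Lecture~14]{Mumford}, and the invariant theory in \S6.2 is Simpson's \cite{Simpson}. For the commutative case, see Langer \cite{Langer} on deriving boundedness from Bogomolov's inequality, and Anghel--Chindea \cite{AC} on Harder--Narasimhan polygons and Boij--S\"oderberg theory.

\section{Preliminaries}

Unless we say otherwise, modules are finitely generated graded left $A$-modules and maps preserve degree. Everything applies equally to right modules. We put $\mm=A_{\geq1}$ and $M(a)_j=M_{a+j}$.

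\subsection{Hilbert series and Chern characters}

We write $h_M(j)=\dim_\Bbbk M_j$ and $H_M(t)=\sum h_M(j)t^j$, and we write $d(M)$ for the Gelfand--Kirillov dimension of $M$. The following facts can be found in \cite[\S2]{ATV}. The series $1/H_A(t)$ is a palindromic polynomial whose zeros are roots of unity. Its degree $\ell\geq4$ is the integer for which $\Ext^4_A(\Bbbk,A)=\Bbbk(\ell)$. The quotient $q_M=H_M/H_A$ is a Laurent polynomial, which can be read off from a free resolution of $M$. The order of the pole of $H_M$ at $t=1$ is $d(M)$.

Hence $h_M(j)$ agrees for large $j$ with a quasi-polynomial $\chi_M(j)$, which we call the \emph{Hilbert polynomial} of $M$. All the $\chi_M$ have a common period. If $d(M)\leq1$, then $\chi_M$ is a periodic function with values in $\ZZ_{\geq0}$. For a quantum $\PP^3$, each $\chi_M$ is a polynomial, $\ell=4$, and the self-dual minimal resolution of $\Bbbk$ is linear; in particular, $A$ is generated in degree one.

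Define additive functions $\ch_i$ by
\[
 q_M(e^{-z})=\sum_{i\geq0}\ch_i(M)z^i .
\]
Thus $\ch_i(A(a))=a^i/i!$. We write $\rk=\ch_0$ and $\deg=\ch_1$. The numbers $\rk M$, $\deg M$, and $2\ch_2(M)$ are integers determined by $\chi_M$. Letting $t$ increase to $1$ in $H_M(t)$ gives the following fact, which we use constantly:
\begin{equation}\label{eq.positivity}
\begin{gathered}
\text{if $d(M)\leq4-i$, then $\ch_j(M)=0$ for $j<i$ and $\ch_i(M)\geq0$,}\\
\text{with equality if and only if $d(M)<4-i$.}
\end{gathered}
\end{equation}
Since $A$ is an Ore domain, $\rk M$ is the usual rank, $M$ is torsion if and only if $d(M)\leq3$, and every torsion-free module embeds in a free one.

\subsection{Duality, regularity, and saturation}

We define
\[
 E^iM:=\Ext^i_A(M,A),\qquad M^*:=E^0M,\qquad
 \ext^i(M,n):=\dim_\Bbbk(E^iM)_{-n}.
\]
Thus $\ext^1(M,n)\neq0$ if and only if there is a nonsplit extension of $M$ by $A(-n)$. The modules $E^iM$ are torsion for $i\geq1$. Local duality \cite[Thm.~5.1]{VdB} says that $\ext^i(M,j+\ell)=\dim H^{4-i}_\mm(M)_j$. In particular, $E^4M$ is finite-dimensional, and it is zero if and only if $M$ has no socle. If $M$ is finite-dimensional, then $E^iM=0$ for $i\ne4$.

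The next two identities hold for free modules, hence for all modules:
\begin{align}
 \ch_j(M)&=(-1)^j\sum_i(-1)^i\ch_j(E^iM),\label{eq.ch.dual}\\
 h_M(j)-\chi_M(j)&=\sum_i(-1)^i\ext^i(M,j+\ell).\label{eq.Euler}
\end{align}

The \emph{regularity} of $M$ is
\begin{equation}\label{eq.reg}
 \reg M:=\max\{n-i\mid \Tor_i^A(\Bbbk,M)_n\ne0\}
 =\max\{n-i\mid\ext^i(M,n)\neq0\}.
\end{equation}
The second maximum is clearly at most the first. For the converse, let $F_\bullet$ be the minimal resolution, and choose a generator of $F_i$ of degree $n=i+\reg M$ with $i$ as large as possible. Then $F_{i+1}$ is generated in degrees $\leq n$, so by minimality the dual generator is a cocycle but not a coboundary.

It follows from \eqref{eq.Euler}, and from applying $\Ext_A(\Bbbk,-)$ to $F_\bullet$, that
\begin{equation}\label{eq.beyond.reg}
 h_M(j)=\chi_M(j)\quad\text{and}\quad \Ext^i_A(\Bbbk,M)_j=0
 \qquad\text{for all $i$ and all $j>\reg M$.}
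\end{equation}

A module is \emph{saturated} if it is torsion-free and has projective dimension at most two. A submodule $N$ of a free module $P$ is saturated if and only if $P/N$ has no socle. Hence every torsion-free module $M$ has finite codimension in a saturated module $\widetilde M$, and $E^i\widetilde M=E^iM$ for $i\leq2$. The module $\widetilde M$ is unique because $\Ext^i_A(\Bbbk,\widetilde M)=0$ for $i\leq1$.

\subsection{Slopes}

Let $x_1\geq\dots\geq x_n$ and $y_1\geq\dots\geq y_n$ be real numbers. We say that $y$ \emph{dominates} $x$ if $x_1+\dots+x_s\leq y_1+\dots+y_s$ for all $s$. Sequences of nonnegative numbers are padded with zeros when their lengths differ. The next lemma is a case of Karamata's inequality.

\begin{lemma}\label{lem.squares}
Suppose $y$ dominates $x$, and either $\sum x_i=\sum y_i$ or $x_n\geq0$. Then $\sum x_i^2\leq\sum y_i^2$, with equality only if $x=y$.
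\end{lemma}

\begin{proof}
The difference is $\sum(y_i-x_i)^2+2\sum x_i(y_i-x_i)$. Summation by parts shows that the last sum is nonnegative.
\end{proof}

By \eqref{eq.positivity}, a left ideal has degree $\leq0$. By induction on the rank, the degrees of the submodules of a free module are bounded above. The same is then true for every module.

Let $M$ be torsion-free of rank $r$. Its \emph{Harder--Narasimhan polygon} is the least concave function $\pi$ on $[0,r]$ such that $\deg N\leq\pi(\rk N)$ for all $N\subseteq M$. The \emph{slopes} of $M$ are the numbers $\mu_i=\pi(i)-\pi(i-1)$. They satisfy $\mu_1\geq\dots\geq\mu_r$ and $\sum\mu_i=\deg M$. We call $M$ \emph{slope-semistable} if they are all equal.

A submodule of rank $s$ has degree at most the sum of the first $s$ slopes. A quotient of rank $s$ has degree at least the sum of the last $s$. Each vertex of $\pi$ is attained by a submodule with torsion-free quotient. In particular, a nonzero $M$ has a nonzero torsion-free quotient all of whose slopes equal $\mu_r$; we call this its \emph{last quotient}. Define
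\[
 \varepsilon(M):=2\ch_2(M)-\sum_{i=1}^r\mu_i^2 .
\]

\begin{lemma}\label{lem.excess}
The following statements hold for torsion-free modules.
\begin{enumerate}
\item If $0\to M'\to M\to M''\to0$ is exact, then the slopes of $M'$ and $M''$, taken together, dominate those of $M$. Hence
\[
 \varepsilon(M)\geq\varepsilon(M')+\varepsilon(M''),
\]
with equality only if the two lists of slopes coincide.
\item The slopes of $P=\bigoplus A(a_i)$ are the $a_i$, and $\varepsilon(P)=0$.
\item If $N\subseteq M$ and $d(M/N)\leq2$, then $N$ and $M$ have the same slopes and $\varepsilon(N)\leq\varepsilon(M)$. Equality holds if $d(M/N)\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A submodule of $M$ of rank $s$ is an extension of a submodule of $M''$ by a submodule of $M'$. Its degree is therefore at most the sum of the $s$ largest numbers in the combined list. That sum is concave in $s$, so (1) follows from Lemma~\ref{lem.squares}. Part (2) follows from (1) and the obvious direct summands of $P$. For (3), if $L\subseteq M$, then $L$ and $L\cap N$ have the same rank and degree. The assertions about $\varepsilon$ now follow from \eqref{eq.positivity}.
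\end{proof}

\subsection{The Cohen--Macaulay property}

The next result is proved in Appendix~B, using only the material above. For the Sklyanin algebras it is due to Levasseur \cite{Levasseur}.

\begin{proposition}\label{prop.CM}
For every module $M$ and every $i$, $d(E^iM)\leq4-i$. Moreover, $E^iM=0$ when $i<4-d(M)$.
\end{proposition}

\section{Bogomolov's inequality and a vanishing theorem}

\subsection{Proof of Bogomolov's inequality}

\begin{theorem}\label{thm.Bogomolov}
For every torsion-free module $M$, $\varepsilon(M)\leq0$. In particular, if $M$ is slope-semistable, then $(\deg M)^2\geq2\rk(M)\ch_2(M)$.
\end{theorem}

\begin{proof}
The cokernel of $M\hookrightarrow M^{**}$ is $E^2$ of the Auslander transpose of $M$, so it has dimension at most two. By Lemma~\ref{lem.excess}(3), we may replace $M$ by $M^{**}$. Dualizing a presentation of $M^*$ now shows that $M$ is a second syzygy of some module $C$. Hence $\pd M\leq2$, and $W:=E^2M=E^4C$ is finite-dimensional.

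A finite set of homogeneous generators for $E^1M$ defines an extension
\[
 0\longrightarrow P\longrightarrow G\longrightarrow M\longrightarrow0
\]
in which $P$ is free and the connecting map $P^*\to E^1M$ is surjective. Then $E^1G=0$, $E^2G=W$, and $\pd G\leq2$. By Lemma~\ref{lem.excess}, $\varepsilon(M)\leq\varepsilon(G)$.

Let $0\to G_2\to G_1\to G_0\to G\to0$ be a free resolution. Since $E^1G=0$, its dual can be continued to a free resolution
\[
 0\to R_1\to R_0\to G_0^*\to G_1^*\to G_2^*\to W\to0.
\]
The resolution stops at $R_1$ because $A$ has global dimension four. Since $E^iW=0$ for $i\leq3$, dualizing again gives an exact sequence
\[
 0\to G\to R_0^*\to R_1^*\to E^4W\to0.
\]
The image $Z$ of $R_0^*$ has finite codimension in $R_1^*$, so $\varepsilon(Z)=0$. Hence
\[
 \varepsilon(G)=\varepsilon(G)+\varepsilon(Z)\leq\varepsilon(R_0^*)=0.\qedhere
\]
\end{proof}

\subsection{The vanishing theorem}

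\begin{proposition}\label{prop.vanishing}
Let $b,c\geq0$. Suppose $M$ is torsion-free, its slopes are $\leq0$, $\deg M\geq-c$, and $\ch_2(M)\geq-b$. The following statements hold.
\begin{enumerate}
\item $\ext^0(M,n)=0$ for $n>c$.
\item $\ext^1(M,n)=0$ for $n>b+(c+1)^2$.
\item If $M$ is saturated and $j+\ell>b+(c+1)^2$, then
\[
 h_M(j)=\chi_M(j)+\ext^2(M,j+\ell)\geq\chi_M(j).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $M\neq0$ and $c=-\deg M$. Every quotient of $M$ has degree $\geq-c$, whereas every nonzero submodule of $A(-n)$ has degree $\leq-n$. This proves (1).

Suppose $n>b+(c+1)^2$, so that $n\geq c+2$, and let
\[
 0\to A(-n)\to G\to M\to0
\]
be a nonsplit extension. The slopes of $G$ are $\leq0$. Let $\nu_1\geq\nu_2\geq\cdots$ be their absolute values; their sum is $n+c$.

We claim that $\nu_1\leq n-1$. Let $G''$ be the last quotient of $G$. If $\rk G''\geq2$, then $\nu_1\leq\frac12(n+c)\leq n-1$. Otherwise $\nu_1=-\deg G''$ is an integer. Suppose it is at least $n$. Then $G''$ is not a quotient of $M$, so the map $A(-n)\to G''$ is nonzero, hence injective. Its cokernel $T$ is torsion of degree $n-\nu_1\leq0$, so $d(T)\leq2$. By Proposition~\ref{prop.CM}, $E^1T=0$. Thus $A(-n)\to G''$ has a left inverse, and so does $A(-n)\to G$. This contradiction proves the claim.

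It follows that $(n-1,c+1)$ dominates $(\nu_i)$. Theorem~\ref{thm.Bogomolov} and Lemma~\ref{lem.squares} give
\[
 n^2-2b\leq2\ch_2(G)\leq\sum\nu_i^2\leq(n-1)^2+(c+1)^2.
\]
Hence $2n\leq2b+1+(c+1)^2$, contrary to the choice of $n$. This proves (2). Part (3) now follows from \eqref{eq.Euler}.
\end{proof}

\section{Hilbert schemes for \texorpdfstring{$A$}{A}}

\subsection{A uniform bound for regularity}

Fix a free module $P$. After a shift we may assume that it is generated in degrees $\geq0$, so all its submodules have slopes $\leq0$. The bounds in this subsection depend on $A$ only through $H_A$.

\begin{lemma}\label{lem.bounded.generation}
Fix $p\geq0$. As $J$ ranges over the submodules of $P$ generated in degrees $\leq p$, the modules $\widetilde J$ have bounded regularity and only finitely many Hilbert series.
\end{lemma}

\begin{proof}
Let $0\to K\to P'\to J\to0$ be exact, with $P'$ the minimal free cover of $J$. There are finitely many possibilities for $P'$, so we may fix one. Put $c=-\deg P'$.

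Both $J$ and $K$ have slopes $\leq0$, and their degrees sum to $-c$. Hence both degrees lie in $[-c,0]$. By Theorem~\ref{thm.Bogomolov}, $\ch_2(J)$ and $\ch_2(K)$ are at most $\frac12c^2$. Their sum is $\ch_2(P')\geq0$, so both are at least $-\frac12c^2$.

Proposition~\ref{prop.vanishing} therefore applies to both $J$ and $K$. Since $E^2J=E^1K$, we obtain $\ext^i(\widetilde J,n)=0$ for all $i$ and all $n>n_0:=\frac12c^2+(c+1)^2$. By \eqref{eq.reg}, $\reg\widetilde J\leq n_0$. Thus $q_{\widetilde J}$ is a polynomial of degree at most $n_0+2$. It is determined by the numbers $h_{\widetilde J}(j)$ for $j\leq n_0+2$, and these are at most $h_P(j)$.
\end{proof}

\begin{theorem}\label{thm.uniform}
Fix $\chi$. The saturated submodules $N\subseteq P$ with $\chi_N=\chi$ have bounded regularity.
\end{theorem}

\begin{proof}
Suppose $N^1,N^2,\ldots$ are such submodules and $\reg N^\nu\to\infty$. (They may be modules over different algebras with the same Hilbert series.) Let $J^\nu(p)\subseteq N^\nu$ be the saturation of the submodule generated by $N^\nu_{\leq p}$; in this proof $(p)$ is an index, not a shift. By Lemma~\ref{lem.bounded.generation} and a diagonal argument, we may assume that, for each $p$, the Hilbert series of $J^\nu(p)$ is independent of $\nu$ when $\nu$ is large. Let $\chi_p$ be the corresponding Hilbert polynomial.

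We first show that the sequence $(\chi_p)$ is eventually constant. Since $J^\nu(p)\subseteq J^\nu(p+1)$, the ranks are nondecreasing in $p$, so they are eventually constant. From then on the degrees are nondecreasing and $\leq0$, so they are eventually constant, say $-c$. From then on the values of $\ch_2$ are nondecreasing. They are at most $\frac12c^2$ by Theorem~\ref{thm.Bogomolov}, so they too are eventually constant.

Hence, for large $p$, the function $\chi_{p+1}-\chi_p$ is periodic, with a period independent of $p$ and with values in $\ZZ_{\geq0}$. By Proposition~\ref{prop.vanishing}(3), there is a $j_0$ such that $\chi_p(j)\leq h_P(j)$ for all $j\geq j_0$ and all large $p$. Applying this to the $j$ in one period shows that there is a $p_0$ such that $\chi_p=\chi_{p_0}$ for all $p\geq p_0$.

Fix a large $j\geq p_0$. For large $\nu$, the saturated modules $J^\nu(p_0)\subseteq J^\nu(j)$ have the same Hilbert polynomial, so they are equal. Therefore $J^\nu(p_0)$ contains $N^\nu_j$. By Proposition~\ref{prop.vanishing}(3),
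\[
 \chi(j)\leq h_{N^\nu}(j)=h_{J^\nu(p_0)}(j)=\chi_{p_0}(j).
\]
This holds for all large $j$, so $\chi=\chi_{p_0}$. Hence $N^\nu=J^\nu(p_0)$ for all large $\nu$, which contradicts Lemma~\ref{lem.bounded.generation}.
\end{proof}

\begin{corollary}\label{cor.presentations}
Fix free modules $P_0$ and $P_1$. The cokernels of the maps $P_1\to P_0$ have bounded regularity and only finitely many Hilbert series.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem.bounded.generation}, the images have finitely many Hilbert polynomials. So do the kernels, which are saturated submodules of $P_1$. Theorem~\ref{thm.uniform} bounds the regularity of the kernels, and hence that of the cokernels. The last assertion follows as in Lemma~\ref{lem.bounded.generation}.
\end{proof}

\subsection{Proof that \texorpdfstring{$\Quot(F,\chi)$}{Quot(F,chi)} is projective}

From now on $R$ denotes a finitely generated commutative $\Bbbk$-algebra, and a \emph{fiber} means a fiber over a closed point of $\operatorname{Spec}R$.

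Let $F$ be a module. We define $\Quot(F,\chi)(R)$ to be the set of graded quotient modules $M$ of $F\otimes R$ such that $M_j$ is a projective $R$-module of rank $\chi(j)$ for all large $j$. Two quotients are identified if they agree in large degrees. This is Artin and Zhang's Hilbert functor; cf.~\cite[Lem.~E5.3]{AZ}. An algebraic space that is locally of finite type is determined by its values on such $R$, so nothing is lost by restricting to them.

\begin{lemma}\label{lem.extend}
Let $M=\bigoplus_{j>n}M_j$ be a graded $A\otimes R$-module whose components are finitely generated projective $R$-modules. Suppose each fiber of $M$ has the form $\overline M_{>n}$ for a module $\overline M$ with $\reg\overline M<n$. Then $Z:=\Hom_A(\mm,M)_n$ is a finitely generated projective $R$-module whose formation commutes with base change. Moreover, $Z\oplus M$ is a graded $A\otimes R$-module with fibers $\overline M_{\geq n}$.
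\end{lemma}

\begin{proof}
Let $P_\bullet$ be the minimal resolution of $\mm$. Its generators have positive degree, so $\Hom_A(P_\bullet,-)_n$ involves only components of degree $>n$. Thus $\Hom_A(P_\bullet,M)_n$ is a bounded complex of finitely generated projective $R$-modules whose fibers have cohomology $\Ext^i_A(\mm,\overline M)_n$. By \eqref{eq.beyond.reg}, this is $\overline M_n$ for $i=0$ and is zero otherwise. The complex is therefore the direct sum of $Z$ and a split exact complex. The action of $a\in\mm$ on $z\in Z$ is $a\cdot z=z(a)$.
\end{proof}

\begin{theorem}\label{thm.Quot}
For every module $F$ and every $\chi$, the functor $\Quot(F,\chi)$ is represented by a projective $\Bbbk$-scheme.
\end{theorem}

\begin{proof}
The $\Bbbk$-points are the quotients $\overline M$ of $F$ that have no socle and have Hilbert polynomial $\chi$. We may assume there is at least one. Write $F$ as a quotient of a free module. By Theorem~\ref{thm.uniform}, there is an $s$ such that $\reg\overline M<s$ for all these $\overline M$.

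For $n\geq s$, let $G_n(R)$ be the set of quotients of $F_{\geq n}\otimes R$ that are projective of rank $\chi(j)$ in \emph{every} degree $j\geq n$. Thus $\Quot(F,\chi)$ is the direct limit of the $G_n$. A $\Bbbk$-point of $G_n$ maps onto some $\overline M_{\geq n}$, and is equal to it by \eqref{eq.beyond.reg}.

We first show that the truncation map $G_n\to G_{n+1}$ is bijective. Let $M\in G_{n+1}(R)$, and let $Z$ be as in Lemma~\ref{lem.extend}. The natural map $F_n\otimes R\to Z$ is surjective on fibers, hence surjective. So $Z\oplus M\in G_n(R)$. If $M'\in G_n(R)$ also truncates to $M$, then $F_n\otimes R\to Z$ factors through $M'_n$. The resulting surjection $M'_n\to Z$ is an isomorphism because the ranks agree. Hence $\Quot(F,\chi)=G_s$.

There is an $s'$ such that all the kernels of the maps $F_{\geq s}\to\overline M_{\geq s}$ are generated in degrees $\leq s'$. By Nakayama's lemma, the same is true for the $R$-points of $G_s$. Let $Y$ be the closed subscheme of
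\[
 \prod_{j=s}^{s'}\operatorname{Gr}\bigl(h_F(j)-\chi(j),F_j\bigr)
\]
that parametrizes the sequences $(N_j)$ with $A_{j'-j}N_j\subseteq N_{j'}$ for $j\leq j'$. Let $\mathcal M$ be the quotient of $F_{\geq s}\otimes\mathcal O_Y$ by the submodule generated by the universal $N_j$. Then $G_s$ is the subfunctor of $Y$ on which every $\mathcal M_j$ is locally free of rank $\chi(j)$.

Imposing this condition only for $j\leq n$ defines a locally closed subscheme $Y_n\subseteq Y$. By Corollary~\ref{cor.presentations}, the fibers of $\mathcal M$ have finitely many Hilbert functions, so the $Y_n$ have the same points for large $n$. From then on they form a descending chain of closed subschemes of a noetherian scheme, and the chain stabilizes. Hence $G_s$ is a locally closed subscheme of $Y$.

Finally, suppose we are given a point of $G_s$ over the complement of a point in a smooth curve. In each degree, its kernel extends uniquely to a subbundle over the whole curve. These subbundles form a submodule because the quotient bundles are torsion-free over the curve. Hence $G_s$ is proper, and therefore projective.
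\end{proof}

\section{Gotzmann's theorem for a quantum \texorpdfstring{$\PP^3$}{P3}}

In this section and the next, $A$ is a quantum $\PP^3$. We write $\Delta f(m)=f(m)-f(m-1)$ and
\[
 g(x):=\tfrac12(x+1)(x+2),\qquad g_+(x):=g(\max\{x,-1\}).
\]
Checking on free modules gives
\begin{equation}\label{eq.Delta.chi}
 \Delta\chi_M(m)=g(m)\rk M+\left(m+\tfrac32\right)\deg M+\ch_2(M).
\end{equation}
Put $\delta(M):=\Delta\chi_M(0)$. Theorem~\ref{thm.Bogomolov} says that a torsion-free module with slopes $\mu_i$ satisfies
\begin{equation}\label{eq.delta.bound}
 \delta(M)\leq\sum_i g(\mu_i).
\end{equation}
Equality holds when $M$ is free.

\subsection{A substitute for hyperplane sections}

In the commutative case, $\Delta h_N(m)$ is bounded by the number of sections of the restriction of $N(m)$ to a plane. The next result bounds it without restricting.

\begin{proposition}\label{prop.difference}
Let $N\neq0$ be a saturated module with slopes $\mu_1\geq\dots\geq\mu_r$, and put $B(m)=\sum_i g_+(\mu_i+m)$. Then $\Delta h_N(m)\leq B(m)$ for all $m$. If $\mu_r+m\geq0$, then at least one of the following statements holds:
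\begin{enumerate}
\item[(a)] $\Delta h_N(m)\leq B(m)-(\mu_r+m+1)$;
\item[(b)] $\Delta h_N(m)\leq\Delta\chi_N(m)-1$;
\item[(c)] $\Delta h_N(m)=\Delta\chi_N(m)$ and $h_N(m)\leq\chi_N(m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
After a shift we may take $m=0$. We divide the proof into three steps.

\smallskip\noindent
\emph{(1) A formula for $\Delta h_N(0)$.}
Let $0\to F_2\to F_1\to F_0$ be the minimal resolution of $N$. Let $F_i'\subseteq F_i$ be generated by the elements of degree $\leq i$, and put $F_i''=F_i/F_i'$. Both are free. The slopes of $F_i'$ are $\geq-i$, and those of $F_i''$ are $\leq-i-1$. By minimality, $F'$ is a subcomplex of $F$. Since $h_A(j)=\chi_A(j)$ for $j\geq-3$,
\begin{equation}\label{eq.truncated.Euler}
 h_N(j)=\sum_i(-1)^i\chi_{F_i'}(j)\qquad\text{for }j=0,-1.
\end{equation}

Let $K$ be the kernel and $N'$ the image of $H_0(F')\to N$, and put $L=H_1(F')$. The long exact homology sequence gives $H_2(F')=0$, $L\cong H_2(F'')$, and $K\cong H_1(F'')$.

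Put $\lambda=\deg+2\rk$. Among the submodules of $K$ on which $\lambda$ is largest, choose one of least rank. Enlarge it, without changing its rank, until the quotient is torsion-free; this does not decrease $\lambda$. Call the result $K^+$. The slopes of $K/K^+$ are $\leq-2$. On every quotient of $K^+$ we have $\lambda\geq0$, and $\lambda>0$ if the quotient has positive rank.

Let $U\subseteq F_1''$ be the module of cycles whose classes lie in $K^+$, and put $G=H_0(F')/K^+$. There are exact sequences
\begin{gather}
 0\to L\to F_2''\to U\to K^+\to0,\label{eq.U}\\
 0\to K/K^+\to G\to N'\to0.\label{eq.G}
\end{gather}
Both $U$ and $G$ are torsion-free. By \eqref{eq.truncated.Euler},
\begin{equation}\label{eq.three.terms}
 \Delta h_N(0)=\delta(H_0(F'))-\delta(L)=\delta(G)+\delta(U)-\delta(F_2'').
\end{equation}

\smallskip\noindent
\emph{(2) We have $\delta(U)\leq\delta(F_2'')$, with equality only if $L=K^+=0$.}
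Let $y_1\geq y_2\geq\cdots$ be the numbers $-2-\mu$ as $\mu$ runs over the slopes of $U$. Define $z_1\geq z_2\geq\cdots$ in the same way for $F_2''$. All these numbers are nonnegative.

By \eqref{eq.U}, a quotient of $U$ of rank $s$ is an extension of a quotient of $K^+$ by a quotient of $F_2''$ of rank $\leq s$. The value of $-\lambda$ on it is therefore at most $z_1+\dots+z_s$. Hence $z$ dominates $y$. By \eqref{eq.delta.bound} and Lemma~\ref{lem.squares},
\[
 \delta(U)\leq\tfrac12\sum(y_i^2+y_i)\leq\tfrac12\sum(z_i^2+z_i)=\delta(F_2'').
\]
If equality holds, then $\sum y_i=\sum z_i$, so $\lambda(K^+)=\lambda(L)$. But $\lambda(K^+)\geq0$, and $\lambda(L)\leq-\rk L$ because $L\subseteq F_2''$. Hence $L=0$, and $K^+$ has rank and degree zero. Now \eqref{eq.U} splits by Proposition~\ref{prop.CM}. Since $U$ is torsion-free, $K^+=0$.

\smallskip\noindent
\emph{(3) Bounds for $\delta(G)$.}
Since $G$ is a quotient of $F_0'$, its slopes are $\geq0$. Let $w_1\geq w_2\geq\cdots$ be the numbers $\mu+1$ as $\mu$ runs over those slopes, and put $v_i=\max\{\mu_i+1,0\}$. By \eqref{eq.G}, the value of $\deg+\rk$ on a submodule of $G$ is at most its value on the image of that submodule in $N$. Hence $v$ dominates $w$, and
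\[
 \delta(G)\leq\tfrac12\sum(w_i^2+w_i)\leq\tfrac12\sum(v_i^2+v_i)=B(0).
\]
With \eqref{eq.three.terms} and step (2), this proves that $\Delta h_N(0)\leq B(0)$.

Now assume $\mu_r\geq0$, so $v_r\geq1$. Suppose first that $K\neq K^+$, or $\rk N'<r$, or $\deg N'<\deg N$. Then
\[
 \sum w_i\leq\deg N'+\rk N'-\rk(K/K^+)\leq\sum v_i-1.
\]
Thus $(v_1,\ldots,v_{r-1},v_r-1)$ dominates $w$. Hence $\delta(G)\leq B(0)-v_r$, and (a) holds.

In the remaining case, $G=N'$ and $d(N/N')\leq2$. Then $\Delta h_N(0)\leq\delta(N')\leq\delta(N)$. If either inequality is strict, (b) holds. Otherwise $d(N/N')\leq1$ and, by step (2), $L=K=0$. So $F'$ is a resolution of $N'$, and \eqref{eq.truncated.Euler} gives $h_N(0)=\chi_{N'}(0)\leq\chi_N(0)$. This is (c).
\end{proof}

\subsection{Proof of Gotzmann's theorem}

\begin{theorem}\label{thm.Gotzmann}
Let $I$ be a nonzero graded left ideal such that $A/I$ has no socle. Then $\chi_{A/I}(m)$ has the form \eqref{eq.Gotzmann.form}, and $\reg I\leq s$. In particular, $I$ is generated in degrees $\leq s$.
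\end{theorem}

\begin{proof}
Put $c=-\deg I\geq0$ and $N=I(c)$. Then $N$ is saturated, has rank one, and has slope $0$. Put $b=-\ch_2(N)$. By \eqref{eq.Delta.chi}, $\Delta\chi_N(m)=g(m)-b$, so $b$ is an integer. By Theorem~\ref{thm.Bogomolov}, $b\geq0$.

For $m\geq-1$, define
\[
 f(m):=\sum_{j=0}^m\bigl(g(j)-\min\{j+1,b\}\bigr),\qquad u(m):=f(m)-h_N(m).
\]
(The function $f$ is the Hilbert function of the ideal of a plane curve of degree $b$ in the ordinary $\PP^3$.) There is an integer $p$ such that
\begin{equation}\label{eq.plane.curve}
 f(m)=\binom{m+3}3-\sum_{i=1}^b(m-i+2)=\chi_N(m)+p\qquad\text{for }m\geq b-1.
\end{equation}

Since $N$ has slope $0$, it vanishes in negative degrees, so $u(-1)=0$. For $m\geq0$, each alternative in Proposition~\ref{prop.difference} gives $\Delta h_N(m)\leq\Delta f(m)$. Thus $u$ is nondecreasing. Its eventual value is $p$, so $0\leq u(m)\leq p$. By \eqref{eq.plane.curve},
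\[
 \chi_{A/I}(m)=\sum_{i=1}^c\binom{m-i+3}2+\sum_{i=c+1}^{c+b}(m-i+2)+p.
\]
This has the form \eqref{eq.Gotzmann.form} with $s=c+b+p$.

When $m\geq b$, alternatives (a) and (b) imply $u(m)>u(m-1)$, and (c) implies $u(m)=p$. Hence $u(m)=p$, i.e., $h_N(m)=\chi_N(m)$, for all $m\geq b+p-1$. Proposition~\ref{prop.vanishing} now shows that $\ext^0(N,n)=0$ for $n>0$, that $\ext^1(N,n)=0$ for $n>b+1$, and that $\ext^2(N,n)=0$ for $n>b+p+2$. By \eqref{eq.reg}, $\reg N\leq b+p$. Hence $\reg I\leq s$.
\end{proof}

\begin{remark}
The polynomials \eqref{eq.Gotzmann.form} are exactly the Hilbert polynomials of the proper closed subschemes of $\PP^3$ \cite{Gotzmann}. When $c=0$, the inequality $p\geq0$ says that a curve of degree $b$ in a quantum $\PP^3$ has arithmetic genus at most $\frac12(b-1)(b-2)$.

When $\chi$ is $1$ or $m+1$, the proof shows that $h_{A/I}(m)=\chi(m)$ for all $m\geq0$. Thus $\Quot(A,1)$ and $\Quot(A,m+1)$ parametrize the point modules and the line modules. For the Sklyanin algebras these include the families described in \cite[\S4]{Smith}.
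\end{remark}

\section{Moduli of semistable sheaves on a quantum \texorpdfstring{$\PP^3$}{P3}}

For polynomials $f$ and $f'$, we write $f\preceq f'$ if $f(m)\leq f'(m)$ for all large $m$.

\subsection{Comparing Hilbert functions with Hilbert polynomials}

\begin{proposition}\label{prop.comparison}
Fix a real number $a$, an integer $r\geq1$, and $Q\in\QQ[m]$ with leading term $\frac16rm^3$. There is an $m_1$ with the following property. If $N$ is torsion-free of rank $r$, its slopes are $\leq a$, and $\chi_N\preceq Q$, then
\[
 h_N(m)\leq Q(m)\qquad\text{for all }m\geq m_1,
\]
and the inequality is strict unless $\chi_N=Q$.
\end{proposition}

\begin{proof}
We may assume that $N$ is saturated. All constants below depend only on $a$ and $Q$. Choose $D\geq1$ such that $DQ$ has integer coefficients, and write $\Delta Q(m)=rg(m)+\gamma m+\gamma'$. By \eqref{eq.Delta.chi}, $\deg N\leq\gamma$. Put $u=h_N-Q$. We will show that there is an $m_0$ such that, for each $m>m_0$, either
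\begin{enumerate}
\item[(i)] $u(m)\leq u(m-1)-1/D$, or
\item[(ii)] $u(m)\leq0$, with strict inequality unless $\chi_N=Q$.
\end{enumerate}

Suppose first that $\deg N<\gamma$. Let $\gamma_0$ be the largest integer less than $\gamma$. Increase the numbers $\mu_i$, keeping them $\leq a$, until their sum is $\min\{\gamma_0,ra\}$. This does not decrease $B(m)$, and the new numbers lie in a fixed bounded interval. Hence, for large $m$,
\[
 \Delta h_N(m)\leq B(m)\leq rg(m)+\gamma_0m+O(1),
\]
and (i) holds.

Now suppose $\deg N=\gamma$. The slopes of $N$ then lie in a fixed bounded interval, so $B(m)=\Delta Q(m)+O(1)$. Also, $\Delta\chi_N-\Delta Q$ is a constant $\kappa\leq0$ in $\frac1D\ZZ$. For large $m$, alternatives (a) and (b) in Proposition~\ref{prop.difference} imply (i). So does (c) if $\kappa<0$. If $\kappa=0$, then $\chi_N-Q$ is a constant $\leq0$, and (c) implies (ii).

Finally, $h_N(m_0)\leq\sum_{m\leq m_0}rg_+(a+m)$, so $u(m_0)$ is bounded above. Therefore (ii) holds after a bounded number of steps. Once it holds, it holds for all larger $m$.
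\end{proof}

\begin{corollary}\label{cor.Maruyama}
Fix $a$ and $\chi$. The saturated modules with slopes $\leq a$ and Hilbert polynomial $\chi$ have bounded regularity.
\end{corollary}

\begin{proof}
After a shift we may assume that $a\leq0$. Proposition~\ref{prop.vanishing} gives the vanishing of $\ext^0(N,n)$ and $\ext^1(N,n)$ beyond a fixed $n$. Its part (3), combined with Proposition~\ref{prop.comparison} for $Q=\chi$, does the same for $\ext^2(N,n)$.
\end{proof}

\subsection{Construction of the moduli space}

Fix the Hilbert polynomial $\chi$ of a module of rank $r\geq1$ and degree $r\mu$. Put $\chi_{r'}=\frac{r'}r\chi$. A torsion-free module $N$ with $\chi_N=\chi$ is \emph{semistable} if $\chi_{N'}\preceq\chi_{\rk N'}$ for every submodule $N'$. It is \emph{stable} if, in addition, $\chi_{N'}\neq\chi_{\rk N'}$ whenever $0<\rk N'<r$. All the slopes of a semistable module equal $\mu$.

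A \emph{family of semistable sheaves} over $R$ is a finitely generated graded $A\otimes R$-module that is projective of rank $\chi(j)$ in each large degree $j$, and whose fibers agree in large degrees with semistable modules. Two families are identified if they are isomorphic in large degrees.

\begin{theorem}\label{thm.moduli}
The functor of families of semistable sheaves with Hilbert polynomial $\chi$ is corepresented by a projective $\Bbbk$-scheme. The closed points of this scheme correspond to the isomorphism classes of semistable saturated modules that are direct sums of stable ones.
\end{theorem}

\begin{proof}
Choose $m$ larger than the bounds in Proposition~\ref{prop.comparison} and Corollary~\ref{cor.Maruyama} for $a=\mu$ and each of $\chi_1,\ldots,\chi_r$. Let $V$ be a vector space of dimension $\chi(m)$, and let
\[
 Y=\Quot\bigl(A(-m)\otimes V,\chi\bigr).
\]
This is a projective scheme by Theorem~\ref{thm.Quot}. We regard its closed points as quotients $M$ without socle. For $V'\subseteq V$, let $AV'$ be the submodule of $M$ generated by the image of $V'$.

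\smallskip\noindent
\emph{(1) The numerical criterion.}
For large $n$, we have $Y=G_n$ in the notation of the proof of Theorem~\ref{thm.Quot}, and the kernels of the points of $G_n$ are generated in degree $n$. Hence $M\mapsto M_n$ is a proper monomorphism, and so a closed embedding, of $Y$ in the Grassmannian of quotients of $A_{n-m}\otimes V$.

A point of that Grassmannian is semistable for $\operatorname{SL}(V)$ if and only if
\[
 \dim V'\cdot h_M(n)\leq\dim V\cdot h_{AV'}(n)
\]
for all $V'\subseteq V$ \cite[Prop.~1.14]{Simpson}. By Corollary~\ref{cor.presentations}, the modules $M$ and $M/AV'$, and hence the $AV'$, have finitely many Hilbert functions. So, for large $n$, the semistable locus $Y^{\rm ss}$ is defined by
\begin{equation}\label{eq.GIT}
 \dim V'\cdot\chi\preceq\chi(m)\cdot\chi_{AV'}\qquad\text{for all }V'\subseteq V.
\end{equation}

\smallskip\noindent
\emph{(2) A point $M$ lies in $Y^{\rm ss}$ if and only if $M$ is semistable and $V\to M_m$ is injective.}
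Suppose the latter conditions hold. Let $V'\neq0$ and $r'=\rk AV'$. By Proposition~\ref{prop.comparison}, $\dim V'\leq\chi_{r'}(m)$. If this inequality is strict, then \eqref{eq.GIT} follows by comparing leading coefficients. Otherwise $\chi_{AV'}=\chi_{r'}$, and \eqref{eq.GIT} is an equality.

Conversely, assume \eqref{eq.GIT}. Applying it to the kernel of $V\to M_m$ shows that this map is injective. Let $M''$ be a quotient of $M$ of rank $r''$. Applying \eqref{eq.GIT} to the kernel of $V\to M''_m$ and comparing leading coefficients gives $h_{M''}(m)\geq\chi_{r''}(m)$. By Proposition~\ref{prop.comparison},
\begin{equation}\label{eq.quotients}
 \chi_{M''}\succeq\chi_{r''}\quad\text{whenever $M''$ is torsion-free with slopes $\leq\mu$.}
\end{equation}

Let $N$ be the quotient of $M$ by its torsion submodule, so $\deg N\leq r\mu$. Applying \eqref{eq.quotients} to the last quotient of $N$ shows that all the slopes of $N$ equal $\mu$. Applying it to $N$ itself shows that the torsion submodule of $M$ is finite-dimensional, hence zero. Now a torsion-free quotient $M''$ of $M$ either has degree $>r''\mu$ or has all its slopes equal to $\mu$. In both cases $\chi_{M''}\succeq\chi_{r''}$. Hence $M$ is semistable.

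\smallskip\noindent
\emph{(3) The quotient.}
By step (2) and \eqref{eq.beyond.reg}, the closed points of $Y^{\rm ss}$ are the isomorphism classes of pairs consisting of a semistable saturated module $N$ and an isomorphism $V\to N_m$.

A family of semistable sheaves over $R$ is an $R$-point of $\Quot(P,\chi)$ for some free module $P$. By the proof of Theorem~\ref{thm.Quot}, there is a degree beyond which all its fibers embed in their saturations and, having the same Hilbert function, agree with them. Repeated use of Lemma~\ref{lem.extend} extends the family canonically to a module $\bigoplus_{j\geq m}M_j$ with projective components and fibers $N_{\geq m}$. By Nakayama's lemma this module is generated by $M_m$. A local trivialization of $M_m$ therefore gives a morphism to $Y^{\rm ss}$, and two trivializations differ by a point of $\operatorname{GL}(V)$.

Thus natural transformations from our functor to a scheme are the same as $\operatorname{GL}(V)$-invariant morphisms from $Y^{\rm ss}$ to that scheme. Scalars act trivially on $Y$, so the functor is corepresented by the projective scheme $Y^{\rm ss}/\!\!/\operatorname{SL}(V)$.

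The closed points of this scheme are the closed orbits in $Y^{\rm ss}$. By step (2) and the choice of $m$, equality holds in \eqref{eq.GIT} exactly when $V'=N'_m$ for a saturated $N'\subseteq N$ with $\chi_{N'}=\chi_{\rk N'}$. Hence the one-parameter subgroups whose limit lies in $Y^{\rm ss}$ are those that induce a filtration of $N$ by such submodules. The limit is the associated graded module, exactly as in \cite[\S4.4]{HL}. By the Hilbert--Mumford criterion, an orbit is closed in $Y^{\rm ss}$ if and only if it contains all these limits. This happens if and only if $N$ is a direct sum of stable modules.
\end{proof}

\appendix

\section{A dictionary between modules and sheaves}

Let $\mathcal M$ be the image of $M$ in the category of graded modules modulo finite-dimensional ones. When $A$ is the polynomial ring, $\mathcal M$ is a coherent sheaf on $\PP^3$, and the entries in each row have the same meaning.

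\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c}
This paper & Sheaves\\ \hline
$d(M)-1$ & dimension of the support of $\mathcal M$\\
$\chi_M(j)$ & Euler characteristic of $\mathcal M(j)$\\
$\ext^i(M,j+\ell)$, $i\leq2$ & $\dim H^{3-i}(\mathcal M(j))$\\
$\widetilde M$ & $\bigoplus_jH^0(\mathcal M(j))$\\
$\delta(M)$ & Euler characteristic of $\mathcal M$ restricted to a general plane
\end{tabular}
\end{center}

\section{Proof of the Cohen--Macaulay property}

We prove Proposition~\ref{prop.CM}, since we know of no published proof in this generality. As in the three-dimensional case \cite[\S4]{ATV}, we combine Hilbert series with the double-Ext spectral sequence. Its second page has terms $E^pE^qM$, its differentials go from $(p,q)$ to $(p+r,q+r-1)$, and only the terms with $p=q$ survive. If $M$ has no socle, then $E^4M=0$. Since $E^0E^qM=0$ for $q\geq1$, the spectral sequence then shows that
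\begin{equation}\label{eq.spectral}
 E^pE^3M=0\quad\text{for }p\leq2,\qquad\text{and}\qquad E^1E^2M\hookrightarrow E^3E^3M.
\end{equation}
Dividing $M$ by a finite-dimensional submodule changes neither $E^2M$ nor $E^3M$, so \eqref{eq.spectral} holds for all $M$. For a torsion module $T$, formula \eqref{eq.ch.dual} reads
\begin{equation}\label{eq.degree.dual}
 \deg T=\deg E^1T-\deg E^2T+\deg E^3T.
\end{equation}

Call a torsion module \emph{pure} if it has no nonzero submodule of dimension $\leq2$. Call a nonzero pure module \emph{critical} if all its proper quotients have dimension $\leq2$. By induction on the degree, every pure module has a finite filtration with critical factors.

\begin{lemma}\label{lem.pure}
If $S$ is pure, then $d(E^3S)\leq1$.
\end{lemma}

\begin{proof}
We may assume that $S$ is critical. The module $\Gamma=\varinjlim\Hom_A(A_{\geq n},S)$, which need not be finitely generated, has no socle and contains $S$. The quotient $\Gamma/S=H^1_\mm(S)$ is a union of finite-dimensional modules.

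Suppose $d(E^3S)\geq2$. By local duality, $\dim\Gamma_j$ is unbounded as $j\to-\infty$. Fix a nonzero homogeneous $x\in\mm$. Then there are arbitrarily negative $j$ for which some nonzero $v\in\Gamma_j$ satisfies $xv=0$. Since $Av\cap S$ has finite codimension in $Av$, the module $C=(Av)(j)$ is a critical quotient of $A/Ax$, and
\[
 \ch_2(C)\leq\ch_2(S)+j\deg S.
\]
Thus $\ch_2$ is not bounded below on the critical quotients of $A/Ax$.

On the other hand, let $S_1,\ldots,S_n$ be the critical factors in a filtration of the largest pure quotient of $A/Ax$. If $C$ is any critical quotient, then some $S_i$ maps nontrivially to $C$. That map is injective and its cokernel has dimension $\leq2$. Hence $\ch_2(C)\geq\min_i\ch_2(S_i)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem.upper}
For every $M$ and every $i$, $d(E^iM)\leq4-i$.
\end{lemma}

\begin{proof}
Only $i=3$ and $i=2$ need an argument. Let $L=E^3M$, and let $S$ be the largest pure quotient of $L$. By \eqref{eq.spectral}, $E^1S\subseteq E^1L=0$. By \eqref{eq.degree.dual} and Lemma~\ref{lem.pure}, $\deg S=-\deg E^2S\leq0$. Hence $S=0$ and $d(L)\leq2$. This applies to every module, so $d(E^3L)\leq2$ as well. Now \eqref{eq.ch.dual} and \eqref{eq.spectral} give $\ch_2(L)=-\ch_2(E^3L)\leq0$. Therefore $d(L)\leq1$.

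Let $T=E^2M$. By \eqref{eq.spectral} and the previous paragraph, $E^1T$ and $E^3T$ have dimension $\leq1$. By \eqref{eq.degree.dual}, $\deg T\leq0$. Hence $d(T)\leq2$.
\end{proof}

\begin{lemma}\label{lem.lower}
If $\pd T\leq i$, then every nonzero submodule of $T$ has dimension $\geq4-i$.
\end{lemma}

\begin{proof}
This is clear for $i=0,3,4$. Let $i\in\{1,2\}$, and let $K$ be the largest submodule of $T$ of dimension $<4-i$. Since $T/K$ has no socle, the long exact sequence gives $E^3K=E^4K=0$. Hence $\pd K\leq2$.

Suppose $i=1$. Then $E^2K$ embeds in $E^3(T/K)$, so it has dimension $\leq1$. By \eqref{eq.degree.dual}, $d(E^1K)\leq2$. Then \eqref{eq.ch.dual} gives $\ch_2(K)=-\ch_2(E^1K)\leq0$. Thus $d(K)\leq1$ for both values of $i$.

Let $0\to F_2\to F_1\to F_0\to K\to0$ be a free resolution, and let $Z$ be the image of $F_1$. By Lemma~\ref{lem.excess}(3), $Z$ has the same slopes as $F_0$, and $\varepsilon(Z)=0$. Equality therefore holds in Lemma~\ref{lem.excess}(1) for $0\to F_2\to F_1\to Z\to0$. So $F_1$ has the same slopes as $F_2\oplus F_0$. Hence $q_K=0$, i.e., $K=0$.
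\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.CM}]
The first assertion is Lemma~\ref{lem.upper}. Suppose $M\neq0$, let $j$ be the least integer with $E^jM\neq0$, and let $F_\bullet$ be a free resolution of $M$. The cokernel of $F_{j-1}^*\to F_j^*$ has projective dimension $\leq j$ and contains $E^jM$. By Lemmas~\ref{lem.upper} and~\ref{lem.lower}, $d(E^jM)=4-j$. Now \eqref{eq.ch.dual} gives $\ch_j(M)=\ch_j(E^jM)>0$. Hence $d(M)\geq4-j$, which is the second assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} C. Anghel and F. Chindea, \emph{Boij--S\"oderberg and Harder--Narasimhan polygons of vector bundles on projective space}, arXiv:2611.15790.

\bibitem{ATV} M. Artin, J. Tate, and M. Van den Bergh, \emph{Modules over regular algebras of dimension 3}, Invent. Math. \textbf{106} (1991), 335--388.

\bibitem{AZ} M. Artin and J. J. Zhang, \emph{Abstract Hilbert schemes}, Algebr. Represent. Theory \textbf{4} (2001), 305--394.

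\bibitem{BH} W. Barth and K. Hulek, \emph{Monads and moduli of vector bundles}, Manuscripta Math. \textbf{25} (1978), 323--347.

\bibitem{BMT} A. Bayer, E. Macr\`i, and Y. Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014), 117--163.

\bibitem{Chan} D. Chan, \emph{Hilbert schemes for quantum planes are projective}, arXiv:0809.3307.

\bibitem{DV} K. De Naeghel and M. Van den Bergh, \emph{Ideal classes of three dimensional Artin--Schelter regular algebras}, J. Algebra \textbf{283} (2005), 399--429.

\bibitem{ES} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

\bibitem{Gotzmann} G. Gotzmann, \emph{Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. \textbf{158} (1978), 61--70.

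\bibitem{Horrocks} G. Horrocks, \emph{Vector bundles on the punctured spectrum of a local ring}, Proc. London Math. Soc. (3) \textbf{14} (1964), 689--713.

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Ingalls} C. Ingalls, \emph{A classification of four-dimensional Koszul Artin--Schelter regular algebras whose Nakayama automorphism has distinct eigenvalues}, arXiv:2612.06596.

\bibitem{Langer} A. Langer, \emph{On boundedness of semistable sheaves}, arXiv:2107.03125.

\bibitem{Levasseur} T. Levasseur, \emph{Some properties of non-commutative regular graded rings}, Glasgow Math. J. \textbf{34} (1992), 277--300.

\bibitem{LS} T. Levasseur and S. P. Smith, \emph{Modules over the 4-dimensional Sklyanin algebra}, Bull. Soc. Math. France \textbf{121} (1993), 35--90.

\bibitem{LPWZ} D.-M. Lu, J. H. Palmieri, Q.-S. Wu, and J. J. Zhang, \emph{Regular algebras of dimension 4 and their $A_\infty$-Ext-algebras}, Duke Math. J. \textbf{137} (2007), 537--584.

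\bibitem{Mumford} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Ann. of Math. Studies 59, Princeton Univ. Press, 1966.

\bibitem{NS} T. A. Nevins and J. T. Stafford, \emph{Sklyanin algebras and Hilbert schemes of points}, Adv. Math. \textbf{210} (2007), 405--478.

\bibitem{Rains} E. M. Rains, \emph{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.

\bibitem{Reider} I. Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. (2) \textbf{127} (1988), 309--316.

\bibitem{SV} B. Shelton and M. Vancliff, \emph{Schemes of line modules I}, J. London Math. Soc. (2) \textbf{65} (2002), 575--590.

\bibitem{Simpson} C. T. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES \textbf{79} (1994), 47--129.

\bibitem{Smith} S. P. Smith, \emph{The four-dimensional Sklyanin algebras revisited}, arXiv:2610.25541.

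\bibitem{SmithStafford} S. P. Smith and J. T. Stafford, \emph{Regularity of the four dimensional Sklyanin algebra}, Compositio Math. \textbf{83} (1992), 259--289.

\bibitem{TateVdB} J. Tate and M. Van den Bergh, \emph{Homological properties of Sklyanin algebras}, Invent. Math. \textbf{124} (1996), 619--647.

\bibitem{VdB} M. Van den Bergh, \emph{Existence theorems for dualizing complexes over non-commutative graded and filtered rings}, J. Algebra \textbf{195} (1997), 662--679.

\end{thebibliography}
\end{document}
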